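\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gP}{\mathfrak P}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gq}{\mathfrak q}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\solv}{\mathrm{solv}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
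\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}
\title{Solvable points on torsors over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\c{C}iperiani and Wiles proved that a curve of genus one over $\Q$ with semistable Jacobian and points everywhere locally has a point over a solvable extension. We prove that every torsor under an elliptic curve $E/\Q$, defined over any totally real or CM Galois number field, has a point over a solvable extension of that field. The same holds for torsors of odd period under modular abelian varieties. The result includes fields of even degree over which $E$ is not parametrized by any Shimura curve.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

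A variety over a field $k$ has a \emph{solvable point} if it has a point over $k^\solv$, the union of the finite solvable Galois extensions of $k$. Curves of genus $0$, $2$, $3$ and $4$ always have one \cite{pal}. It is an open problem whether this is true of curves of genus one over number fields. Equivalently, one asks whether the restriction map
$$H^1(k,E)\longrightarrow H^1(k^\solv,E)$$
vanishes for every elliptic curve $E$ over a number field $k$. We settle the following case.

\begin{Theorem}\label{thmA}
Let $E$ be an elliptic curve over $\Q$, and let $k$ be a finite Galois extension of $\Q$ which is totally real or CM. Every curve of genus one over $k$ with Jacobian $E_k$ has a solvable point.
\end{Theorem}

Nothing is assumed about the reduction of $E$, its Galois representations, or the local points of the curve. In particular every $E$-torsor over $\Q^\ab$ has a point over $\Q^\solv$. The $2$-primary part of Theorem \ref{thmA} is elementary, and the rest is a special case of the next result.

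\begin{Theorem}\label{thmB}
Let $k$ be as in Theorem \ref{thmA}, and let $B$ be an abelian variety over $k$ which is a $k$-isogeny factor of a product of modular Jacobians $J_0(N_i)$. Every $B$-torsor over $k$ of odd period has a solvable point.
\end{Theorem}

The closest earlier work is that of \c{C}iperiani and Wiles \cite{cw}, who treat $k=\Q$ when $E$ is semistable and the curve has points everywhere locally. Kim \cite{kim} recovers part of their theorem from Kolyvagin's conjecture, with better control of the splitting field. Both arguments split the torsor using Heegner points.

The main new case here is that of even degree, where such points need not exist. Suppose $E$ has integral $j$-invariant, and let $k$ be a totally real field of even degree over which $E$ has good reduction everywhere. The quaternion algebra of a Shimura curve over $k$, or over any totally real extension of $k$, is ramified at a finite prime. So none of these curves parametrizes $E$, and enlarging $k$ does not help.

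We use instead the CM points of a totally real field $F$ of \emph{odd} degree which does not contain $k$. Given an odd prime power $p^a$, we construct $F$ so that its Galois closure has group $(\Z/p^a\Z)\wr\Gal(k/\Q)$ and its embeddings form an affine space. The affine functions on this space, modulo constants, give the module $\Ind_k^\Q(\Z/p^a\Z)$. A cohomology class over $k$ can therefore be moved into a representation built from anticyclotomic characters of a CM extension of $F$. For infinitely many of these characters the CM point is nontrivial, by Cornut and Vatsal \cite{cv}. We then follow the principle of \cite{cw}, and write our class as a combination of ramified classes of Kolyvagin. The error in this step is bounded independently of $k$, and is removed by passing up the cyclotomic tower.

We do not solve the general problem. Our argument does not reach number fields that are neither totally real nor CM, arbitrary Jacobians over $k$, or the $2$-primary part of Theorem \ref{thmB} in dimension greater than one.

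\bigskip
We use the following conventions. The prime $p$ is odd. Number fields lie in a fixed $\bar\Q$, we write $G_L=\Gal(\bar\Q/L)$, and $\tau$ is a complex conjugation. If $R$ is the ring of integers of a finite extension of $\Q_p$, its valuation is normalized by $\ord(p)=1$. The valuation of an element of a free $R/p^N$-module is the least valuation of its coordinates. A \emph{lattice} is a free $R$-module of finite rank with a Galois action of finite image. A cohomology class is \emph{locally trivial} if it vanishes at every place.

\section{CM points and derived classes}\label{derived}

In this section $f$ is a newform of weight two, level $N_f$ and trivial character, without complex multiplication. Let $M$ be its totally real Hecke field and $\cO$ the ring of integers of $M$. We choose the associated abelian variety $A/\Q$ so that $\cO$ acts on it. Fix a prime $\gp\mid p$ of $\cO$, and an imaginary quadratic field $K_0$ in which all primes dividing $pN_f$ split.

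Section \ref{cm} records results of \cite{cv,nek}. The construction in Section \ref{classes} is Kolyvagin's \cite{kol}, in the explicit form of \cite{mcc,nek}; see also \cite{how} for its twists by anticyclotomic characters. As in \cite{nek}, we allow bounded errors in place of hypotheses on the residual representation.

\subsection{The Galois image}

Let $\Phi$ be a finite extension of $M_\gp$, with ring of integers $R$. Put
$$T=T_\gp(A)\otimes_{\cO_\gp}R,\qquad V=T\otimes_R\Phi,\qquad W=V/T,\qquad \cA(L)=A(L)\otimes_\cO R.$$
Then $T$ is free of rank two, with cyclotomic determinant. The module $\cA=\cA(\bar\Q)$ is divisible, with torsion submodule $W$. We identify $T/p^N$ with $W[p^N]$.

\begin{Def}
Let $\cL$ be a $G_L$-lattice and $\Omega/L$ an algebraic extension such that $G_\Omega$ acts trivially on $\cL$. A class in $H^1(L,W\otimes\cL)$ or $H^1(L,(T/p^N)\otimes\cL)$ is \emph{split by} $\Omega$ if its image in $H^1(\Omega,\cA)\otimes_R\cL$ is zero.
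\end{Def}

The classes split by $\Omega$ form an $R$-module, and maps of lattices preserve them.

Let $\Q^{\mathrm{cm}}$ be the union of all CM fields and let $G^0$ be the closed commutator subgroup of $G_{\Q^{\mathrm{cm}}}$. Thus $G^0$ is normal in $G_\Q$ and fixes every abelian extension of a CM field. Write $\cN$ for its image in $\mathrm{Aut}(T)$.

\begin{Lem}\label{image}
There is an integer $c\ge0$, depending only on $A$ and $\gp$, with the following properties.
\begin{enumerate}
\item The $R$-span of $\cN$ contains $p^c\End_R(T)$.
\item Let $L_1/L_0$ be a Galois extension of number fields fixed by $G^0$, let $\cL$ be a $\Gal(L_1/L_0)$-lattice, and put $L=L_1(A[\gp^\infty])$. If $X$ is $W\otimes\cL$ or $(T/p^N)\otimes\cL$, then $p^c$ kills $H^0(L/L_0,X)$ and $H^1(L/L_0,X)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Take first $R=\cO_\gp$. The image of $G_\Q$ is Zariski dense in $GL(V)$ by \cite{ribet}. The normal subgroup $G_{\Q^{\mathrm{cm}}}$ contains all commutators $[g,\tau]$. These do not all act as scalars, because $\tau$ is not scalar and $PGL_2$ has trivial center. Hence the Zariski closure of the image of $G_{\Q^{\mathrm{cm}}}$ contains $SL(V)$, and $\cN$ is Zariski dense in $SL(V)$. This gives (a).

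The $\Q_p$-Lie algebra of $\cN$ spans $\mathfrak{sl}(V)$ over $\Phi$. It is therefore semisimple and has no invariants on $V$, so its cohomology with coefficients in $V$ vanishes. By Lazard's comparison theorem \cite{lazard}, $H^i(\cN,V)=0$ for all $i$. The finitely generated modules $H^i(\cN,T)$ are thus finite. It follows that one power of $p$ kills $H^0$ and $H^1$ of $\cN$ with coefficients in $W$ and in every $T/p^N$. These conclusions persist when $R$ is enlarged.

In (b), the image of $G^0$ is a normal subgroup of $\Gal(L/L_0)$ isomorphic to $\cN$. As a module for this subgroup, $X$ is a sum of copies of $W$ or of $T/p^N$. Now use inflation-restriction.
\end{proof}

\subsection{CM points}\label{cm}

For the rest of Section \ref{derived}, $F$ is a totally real field of odd degree with a prime $\gP$ such that $F_\gP=\Q_p$, and $K=FK_0$. For an ideal $\gn$ of $\cO_F$ let $K[\gn]$ be the ring class field with Galois group
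$$\widehat K^\times/K^\times\widehat F^\times(\widehat\cO_F+\gn\widehat\cO_K)^\times$$
over $K$. It is Galois over $F$, and complex conjugation acts on this group by inversion. The union of the fields $K[\gP^s]$ contains a unique $\Z_p$-extension $K_\infty$ of $K$.

Take $s$ so large that $1$ is the only root of unity in $K$ congruent to $1$ modulo $\gP^s$. Put $H=K[\gP^s]$, and $H(\gn)=K[\gP^s\gn]$ for $\gn$ a squarefree product of primes of $F$ inert in $K$. By class field theory
$$\Gal(H(\gn)/H)=\prod_{\gl\mid\gn}G_\gl,$$
where $G_\gl$ is the inertia group at $\gl$ and is cyclic of order $m_\gl=\Nm\gl+1$. The prime $\gl\cO_K$ splits completely in $H(\gn)$ if $\gl\nmid\gn$. We write $a_\gl\in\cO$ for the trace on $T$ of a Frobenius element at $\gl$, and $\Fr_\gl$ for the Frobenius endomorphism of the reduction of $A$ modulo $\gl$.

\begin{Def}\label{good}
A nontrivial character $\chi:\Gal(K_\infty/K)\to\bar M_\gp^\times$ of finite order is \emph{good} if it factors through $\Gal(H/K)$ for some $H$ as above, and there are points $z(\gn)\in A(H(\gn))$ with the following properties. Here $\gn$ runs over the squarefree products of inert primes outside some finite set, and $R$ contains the values of $\chi$.
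\begin{enumerate}
\item $\Tr_{H(\gn\gl)/H(\gn)}z(\gn\gl)=a_\gl z(\gn)$.
\item $z(\gn\gl)\equiv\Fr_\gl z(\gn)$ modulo every prime above $\gl$.
\item For both signs, $\sum_{g\in\Gal(H/K)}\chi^{\pm1}(g)\,gz(1)$ is not torsion in $\cA(H)$.
\item The $\chi$- and $\chi^{-1}$-eigenspaces of the module of locally trivial classes in $H^1(H,\cA)$ are finite.
\end{enumerate}
\end{Def}

\begin{Thm}[Cornut--Vatsal, Nekov\'a\v r]\label{input}
There are infinitely many good characters, and the set of them is stable under $\Gal(\bar M_\gp/M_\gp)$.
\end{Thm}
\begin{proof}
By \cite{dieulefait}, every newform of weight at least two admits base change to every totally real field. So $f$ gives a Hilbert newform over $F$, with trivial central character, and all primes dividing its level split in $K$. Since $[F:\Q]$ is odd, there is a quaternion algebra over $F$ split at all finite places and at exactly one real place. Take the Shimura curve attached to an Eichler order of the level of this newform. By Jacquet--Langlands and Faltings, $A_F$ is a quotient of the new part of its Jacobian.

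The curve has CM points of every conductor $\gP^s$. Theorem 4.1 of \cite{cv} applies to $\gP$-new quotients, and allows $\gP$ to divide the level. We use it with the trivial character of the torsion subgroup of $\varprojlim\Gal(K[\gP^s]/K)$. It states that for all large $s$, the image $z(1)$ of a suitable CM point of conductor $\gP^s$ has nonzero $\chi$-component for some character $\chi$ of conductor $\gP^s$ trivial on that subgroup. Since $A(H)\otimes\Q$ is an $M$-vector space, the same holds for all conjugates of $\chi$ over $M$. These include $\chi^{-1}$, because $M$ is real. This proves (c).

The points $z(\gn)$ and the relations (a) and (b) are constructed in \cite[\S4]{nek}. Theorem 3.2 of \cite{nek} says that, for $A$ without complex multiplication, nontriviality of a character component of the CM point implies finiteness of the same component of the Shafarevich--Tate group. This is (d).
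\end{proof}

\subsection{Kolyvagin's classes}\label{classes}

Fix a good character $\chi$ with values in $R$, together with $H$ and the points $z(\gn)$. Put $T_\chi=T\otimes\chi$ and $W_\chi=W\otimes\chi$. A class in $H^1(K,T_\chi/p^N)$ is \emph{Selmer at} a place $v$ if it dies in $H^1(H_w,\cA)$ for every $w\mid v$.

Call a prime $\gl$ of $F$ \emph{$N$-admissible} if it is inert in $K$, lies outside the finite set in Definition \ref{good}, and $p^N$ divides both $m_\gl$ and $a_\gl$ in $R$. Inert primes do not divide $pN_f$. We write $\gl$ also for the prime of $K$ above it. Its decomposition group in $G_K$ acts trivially on $T_\chi/p^N$.

Fix a generator $\sigma_\gl$ of $G_\gl$ and a place of $\bar\Q$ over $\gl$. For a class $x$, let $\partial_\gl x\in T/p^N$ be its value on an element of inertia lifting $\sigma_\gl$. This identifies the quotient of $H^1(K_\gl,T_\chi/p^N)$ by its unramified part with $T/p^N$. The class $x$ is Selmer at $\gl$ exactly when $\partial_\gl x=0$. In that case we write $\loc_\gl x\in T/p^N$ for its value on the Frobenius of $K_\gl$.

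\begin{Prop}\label{kolyvagin}
There is a class $y\in H^1(K,T_\chi)$ of infinite order with the following property. For every $N$, and every product $\gn$ of at most two distinct $N$-admissible primes, there is a class $\kappa_\gn\in H^1(K,T_\chi/p^N)$ such that
\begin{enumerate}
\item $\kappa_1$ is the reduction of $y$;
\item $\kappa_\gn$ is split by $K^\ab$, and is Selmer at all places not dividing $\gn$;
\item $\partial_\gl\kappa_\gn=\Fr_\gl(\loc_\gl\kappa_{\gn/\gl})$ for $\gl\mid\gn$.
\end{enumerate}
\end{Prop}
\begin{proof}
Put $D_\gl=\sum_{i=1}^{m_\gl-1}i\sigma_\gl^i$, so that $(\sigma_\gl-1)D_\gl=m_\gl-\Tr_{G_\gl}$. Let $D_\gn=\prod_{\gl\mid\gn}D_\gl$, and define elements of $\cA(H(\gn))$ by
$$P_\gn=D_\gn z(\gn),\qquad
b_\gl=D_{\gn/\gl}\Big(\frac{m_\gl}{p^N}z(\gn)-\frac{a_\gl}{p^N}z(\gn/\gl)\Big).$$
The trace relation gives $(\sigma_\gl-1)P_\gn=p^Nb_\gl$ and $\Tr_{G_\gl}b_\gl=0$. If $\gn=\gl\gm$, it also gives
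$$(\sigma_\gm-1)b_\gl=\frac{m_\gl m_\gm}{p^N}z(\gn)-\frac{m_\gl a_\gm}{p^N}z(\gl)-\frac{a_\gl m_\gm}{p^N}z(\gm)+\frac{a_\gl a_\gm}{p^N}z(1)=(\sigma_\gl-1)b_\gm.$$
Hence $\sigma_\gl\mapsto b_\gl$ extends to a cocycle $b$ on $\Gal(H(\gn)/H)$, and $p^Nb(g)=(g-1)P_\gn$. Choose $Q_\gn\in\cA$ with $p^NQ_\gn=P_\gn$. Then
$$c_\gn(g)=(g-1)Q_\gn-b(g)$$
is a cocycle on $G_H$ with values in $T/p^N$.

The image of $c_\gn$ in $H^1(H,\cA)$ is the class of $-b$. It dies over $H(\gn)$, which is unramified over $H$ away from $\gn$. Let $t$ be the product of the orders of the geometric component groups of the N\'eron model of $A_H$. By \cite[I.3.8]{milne}, $t$ kills the class of $b$ at every place not dividing $\gn$. Since $T_\chi=T$ over $H$, we may put $\kappa_\gn=t\cdot\mathrm{cor}_{H/K}(c_\gn)$, and define $y$ in the same way from the Kummer class of $z(1)$. The restriction of $\kappa_\gn$ to $H$ is $t\sum\chi(g)\,gc_\gn$. This gives (a) and (b), and $y$ has infinite order by Definition \ref{good}(c).

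For (c), denote reduction at the chosen place over $\gl$ by a bar. Reduction is injective on $T/p^N$. If $\sigma$ lies in inertia and lifts $\sigma_\gl$, the congruence relation gives
$$\overline{c_\gn(\sigma)}=-\bar b_\gl=-(m_\gl\Fr_\gl-a_\gl)\bar Q_{\gn/\gl}.$$
From $\Fr_\gl^2-a_\gl\Fr_\gl+\Nm\gl=0$ we obtain
$$\Fr_\gl(m_\gl\Fr_\gl-a_\gl)=\Nm\gl\cdot(\Fr_\gl^2-1).$$
As $\gl$ splits completely in $H(\gn/\gl)/K$, the element $(\Fr_\gl^2-1)\bar Q_{\gn/\gl}$ is the value of $c_{\gn/\gl}$ on Frobenius. Since $\Nm\gl\equiv-1\pmod{p^N}$ and $\Fr_\gl^2=1$ on $T/p^N$, the relation (c) holds for $c_\gn$. The conjugates $gc_\gn$ arise by the same construction from the conjugate points, so they satisfy it too. Summing gives (c).
\end{proof}

Pair $T_\chi$ with $T_{\chi^{-1}}$ into $R(1)$ by the determinant. Let $y^*\in H^1(K,T_{\chi^{-1}})$ be the analogue of $y$ for $\chi^{-1}$. Local Kummer images are isotropic for the Weil pairing of a polarization, and this pairing is a fixed nonzero multiple of the determinant. So after replacing $y^*$ by a nonzero multiple, independent of $N$, it is orthogonal at $v$ to every class which is Selmer at $v$.

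At an $N$-admissible prime, the local pairing with $y^*$ has the form $x\mapsto h_\gl(\partial_\gl x)$ for a linear form $h_\gl$ on $T/p^N$. By local duality $\ord(h_\gl)=\ord(\loc_\gl y^*)$. The reciprocity law gives
\begin{equation}\label{reciprocity}
\sum_{\gl\in Q}h_\gl(\partial_\gl x)=0
\end{equation}
whenever $x$ is Selmer outside a finite set $Q$ of $N$-admissible primes.

\subsection{Splitting ramified classes}\label{splitting}

In this subsection \emph{bounded} means bounded independently of $N$ and of the auxiliary primes, though possibly in terms of their number. Bounds may depend on $F$ and $\chi$.

Let $L=L_1(A[\gp^\infty])$, where $L_1$ is a finite Galois extension of $F$ which contains $H$ and is fixed by $G^0$. For $x\in H^1(K,T_\chi/p^N)$ and $\sigma\in G_L$ put
$$x[\sigma]=x\big((\sigma\tau)^2\big)=x(\sigma)+x(\tau\sigma\tau).$$
This is a homomorphism in $\sigma$. Classes $x_1,\dots,x_r$ are \emph{$C$-independent} if every relation $\sum a_ix_i=0$ with $a_i\in R/p^N$ has all $p^Ca_i=0$.

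\begin{Lem}\label{cheb}
For each $C$ there is a $C'$, independent of $N$, with the following property. If $x_1,\dots,x_r$ are $C$-independent, then the $R$-span of the vectors $(x_i[\sigma])_i$, for $\sigma\in G_L$, contains $p^{C'}(T/p^N)^r$.
\end{Lem}
\begin{proof}
Let $T'$ be $T_\chi$ with the action of $G_K$ composed with conjugation by $\tau$. The $R$-span $Y$ of the vectors
$$\big((x_i(\sigma))_i,\ (x_i(\tau\sigma\tau))_i\big)\in(T_\chi/p^N)^r\oplus(T'/p^N)^r$$
is stable under $G_K$. Over $\Phi$ the representations $T_\chi$ and $T'$ are absolutely irreducible. Their determinants differ by $\chi^4\neq1$, so they are not isomorphic. Thus the image of $R[G_K]$ contains $p^e(\End T_\chi\times\End T')$ for some $e$.

Let $Y_1$ be the first projection of $Y$. Then $\End(T)Y_1=T\otimes Z$ for a submodule $Z$ of $(R/p^N)^r$, and $Y$ contains $p^e(T\otimes Z)\oplus0$. If $(a_i)$ is orthogonal to $Z$, then $\sum a_ix_i$ vanishes on $G_L$. By Lemma \ref{image}(b) and independence, $p^{c+C}a_i=0$ for all $i$. Duality over $R/p^N$ now shows that $Z\supset p^{c+C}(R/p^N)^r$. The span in the statement is the image of $Y$ under addition of the two components, so we may take $C'=e+c+C$.
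\end{proof}

The reduction of $y$ is $C$-independent for a bounded $C$, because $y$ has infinite order in a finitely generated $R$-module. Taking $N$ large in the lemma, and arguing in the same way for $\chi^{-1}$, we see that
\begin{equation}\label{nonzero}
\sigma\mapsto y\big((\sigma\tau)^2\big)\quad\text{and}\quad\sigma\mapsto y^*\big((\sigma\tau)^2\big)
\end{equation}
are nonzero homomorphisms $G_L\to T$. This holds for every complex conjugation $\tau$.

\begin{Thm}\label{span}
Given $C$ and $m$, there is a $C'$ such that the following holds for all large $N$. Let $Q$ be a set of at most $m$ primes which are $N$-admissible and satisfy
$$\ord(\loc_\gl y)\le C,\qquad\ord(\loc_\gl y^*)\le C.$$
If $x\in H^1(K,W_\chi)$ is killed by $p^N$ and vanishes at every place outside $Q$, then $p^{C'}x$ is split by $K^\ab$.
\end{Thm}
\begin{proof}
Lift $x$ to $H^1(K,T_\chi/p^N)$. The lift is Selmer outside $Q$. By Definition \ref{good}(d), a bounded multiple of a class which is Selmer everywhere is split by $H$. It is therefore enough to make a bounded multiple of $x$ Selmer everywhere by subtracting classes $\kappa_\gn$. We may assume that $Q$ is not empty.

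We first choose one more prime. For $\gl\in Q$ the vector $\partial_\gl\kappa_\gl=\Fr_\gl\loc_\gl y$ has bounded valuation, while $\partial_\gl y=0$. Applying $\partial_\gl$ and then $\loc_\gl$ to a relation shows that $y$ and $\kappa_\gl$ are $2C$-independent, if we take $C$ to be an integer. Put
$$q_\gl(\sigma)=\det\big(y[\sigma],\kappa_\gl[\sigma]\big).$$
If a quadratic form maps a subgroup into an ideal, it maps the $R$-span of that subgroup into the same ideal. So by Lemma \ref{cheb} each $q_\gl$ takes a value of bounded valuation. By (\ref{nonzero}), so does one coordinate $q_0(\sigma)$ of $y^*[\sigma]$.

These values can be attained simultaneously. Choose an element $\sigma_j$ which works for each function $q_j$. Then every $q_i(\prod_j\sigma_j^{t_j})$ is a polynomial in the $t_j$ of degree at most two, with a coefficient of bounded valuation. Lift these polynomials to $R$. By Gauss's lemma their product has a coefficient of bounded valuation, and its degree $d$ is bounded. A polynomial of degree $d$ which maps all integer points into an ideal $J$ has coefficients in $J/d!$. Hence the product has bounded valuation at some integer point.

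Let $\sigma$ be the resulting element of $G_L$. By the Chebotarev theorem choose a prime $\gm\notin Q$ of $F$ whose Frobenius is close to $\sigma\tau$. Then $\gm$ is $N$-admissible, and
$$\loc_\gm y^*\quad\text{and}\quad\det(\loc_\gm y,\loc_\gm\kappa_\gl)\qquad(\gl\in Q)$$
have bounded valuation.

For $\gl\in Q\cup\{\gm\}$ put $s_\gl=\partial_\gl\kappa_\gl$. Both $s_\gl$ and $h_\gl$ have bounded valuation, and $h_\gl(s_\gl)=0$ by (\ref{reciprocity}). Choose coordinates with $s_\gl=(\alpha,0)$, and write $h_\gl(w)=\beta_1w_1+\beta_2w_2$. Then $\alpha\beta_1=0$, so $N-\ord(\beta_1)$ is bounded above. For large $N$ it follows that $\beta_2$ has bounded valuation. We draw two conclusions.
\begin{itemize}
\item[(i)] A bounded power of $p$ carries $\ker h_\gl$ into $Rs_\gl$.
\item[(ii)] If $\det(s_\gl,w)$ has bounded valuation, so does $h_\gl(w)$.
\end{itemize}

For $\gl\in Q$, Proposition \ref{kolyvagin}(c) gives
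$$\det(s_\gm,\partial_\gm\kappa_{\gl\gm})=-\det(\loc_\gm y,\loc_\gm\kappa_\gl).$$
By (ii) and (\ref{reciprocity}), the element
$$h_\gl(\partial_\gl\kappa_{\gl\gm})=-h_\gm(\partial_\gm\kappa_{\gl\gm})$$
has bounded valuation. After multiplying $x$ by a bounded power of $p$ and subtracting multiples of the $\kappa_{\gl\gm}$, we obtain a class $x'$ with $h_\gl(\partial_\gl x')=0$ for all $\gl\in Q$. By (\ref{reciprocity}) the same holds at $\gm$. By (i), a bounded multiple of $x'$ becomes Selmer everywhere after subtracting multiples of the $\kappa_\gl$, for $\gl\in Q\cup\{\gm\}$.
\end{proof}

\section{Solvable points}

We keep $A$, $\gp$ and $K_0$, and the constant $c$ of Lemma \ref{image}. The constant $C'$ of Theorem \ref{span} depends on $F$ and $\chi$. In Sections \ref{dividing} and \ref{induced} we replace it by one which does not. Section \ref{auxiliary} then chooses $F$ to fit a given class over a given totally real field.

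\subsection{Dividing locally trivial classes}\label{dividing}

Let $L_1$ be a finite Galois extension of $\Q$ fixed by $G^0$, let $\cL$ be a $\Gal(L_1/\Q)$-lattice, and put $L=L_1(A[\gp^\infty])$. Set
$$D=W\otimes\cL,\qquad D^*=\Hom_{\Z_p}(T\otimes\cL,\mu_{p^\infty})\cong W\otimes\Hom_R(\cL,R).$$
Let $S$ be a finite set of places containing $p$, $\infty$, and the primes ramified in $L$. Write $\Q_S$ for the maximal extension unramified outside $S$, and $G_S=\Gal(\Q_S/\Q)$.

\begin{Prop}\label{divide}
Every dense subset of the coset $\Gal(\Q_S/L)\tau$ contains elements $\phi_1,\dots,\phi_m$ with the following property. Let $b\ge1$. Let $Q=\{\ell_1,\dots,\ell_m\}$ be a set of primes outside $S$ such that each $\ell_i$ has a Frobenius element sufficiently close to $\phi_i$, in terms of $b$. Then for every locally trivial $\xi\in H^1(\Q,D)$ there is an $x\in H^1(\Q,D)$, vanishing at all places outside $Q$, such that
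$$p^bx=p^{6c}\xi.$$
\end{Prop}
\begin{proof}
For $\phi$ in the coset, evaluation of cocycles defines a map
$$e_\phi:H^1(G_S,D^*)\longrightarrow D^*/(\tau-1)D^*.$$
Suppose $e_\phi(z)=0$ for all $\phi$ in the dense subset. By continuity this holds on the whole coset. So the $R$-span $Y$ of $z(\Gal(\Q_S/L))$ is a Galois stable submodule on which $\tau$ acts as $-1$. Choose $s\in\mathrm{Aut}(T)$ interchanging the two eigenlines of $\tau$. By Lemma \ref{image}(a), $p^c(s\otimes1)Y$ is contained in $Y$. But $\tau$ acts on it as $+1$, so $p^cY=0$. Hence $p^cz$ is inflated from $\Gal(L/\Q)$, and $p^{2c}z=0$ by Lemma \ref{image}(b).

The $R$-module $H^1(G_S,D^*)$ is cofinitely generated, hence Artinian. We may therefore choose finitely many $\phi_i$ in the dense subset such that $p^{2c}$ kills $\bigcap_i\ker e_{\phi_i}$.

Given $b$ and $Q$, put
$$Z=\ker\Big(H^1(G_{S\cup Q},D^*[p^b])\longrightarrow\bigoplus_{\ell\in Q}H^1(\Q_\ell,D^*[p^b])\Big).$$
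This is a subgroup of the finite group $H^1(G_S,D^*[p^b])$. If the Frobenius elements are close enough to the $\phi_i$, then $Z$ maps into $\bigcap_i\ker e_{\phi_i}$. The kernel of this map is a subquotient of $H^0(\Q,D^*)$. Thus $p^{3c}Z=0$.

We apply Poitou--Tate duality \cite[I.4.10]{milne} twice. The obstruction to dividing $\xi$ by $p^b$ is an element of $H^2(G_{S\cup Q},D[p^b])$ which vanishes at all places of $S\cup Q$. The group of such elements is dual to a subgroup of $Z$. So $p^{3c}\xi=p^bx_1$ for some $x_1\in H^1(G_{S\cup Q},D)$.

At each $v\in S$ the class $x_1$ is killed by $p^b$, and so comes from $H^1(\Q_v,D[p^b])$. The cokernel of
$$H^1(G_{S\cup Q},D[p^b])\longrightarrow\bigoplus_{v\in S}H^1(\Q_v,D[p^b])$$
is dual to a quotient of $Z$. Hence $p^{3c}x_1$ agrees on $S$ with the image $x_2$ of a class in $H^1(G_{S\cup Q},D[p^b])$. Put $x=p^{3c}x_1-x_2$. Then $p^bx=p^{6c}\xi$, and $x$ vanishes on $S$. At $v\notin S\cup Q$ it is unramified. There Frobenius has no eigenvalue $1$ on $V\otimes\cL$, by the Weil bounds, so the unramified cohomology of $D$ is zero.
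\end{proof}

\subsection{Induced lattices}\label{induced}

Let $F$, $\gP$ and $K$ be as in Section \ref{cm}, and let $\cX$ be a finite set of good characters with values in $R$.

\begin{Thm}\label{lattice}
Let $\cL$ be any $G_\Q$-stable lattice in $\bigoplus_{\chi\in\cX}\Ind_K^\Q\Phi(\chi)$, and let $\Omega$ be a Galois extension of $\Q$ containing $K^\ab$. If $\xi\in H^1(\Q,W\otimes\cL)$ is locally trivial, then $p^{6c}\xi$ is split by $\Omega$.
\end{Thm}
\begin{proof}
Let $L_1$ be the Galois closure over $\Q$ of the compositum of the fields $H$ attached to the $\chi\in\cX$. It is abelian over the Galois closure of $K$, which is a CM field. So $L_1$ is fixed by $G^0$, and we are in the situation of Section \ref{dividing}. We take $S$ to contain the primes dividing $N_f$.

Let $g$ run over representatives of $G_F\backslash G_\Q$, and let $y_\chi$ and $y_\chi^*$ be the classes of Section \ref{classes}. Consider the $\phi=\sigma\tau$ in $\Gal(\Q_S/L)\tau$ such that
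\begin{equation}\label{generic}
y_\chi(g\phi^2g^{-1})\neq0\quad\text{and}\quad y^*_\chi(g\phi^2g^{-1})\neq0
\end{equation}
for all $g$ and $\chi$. Each of these expressions is a nonzero homomorphism in $\sigma$, by (\ref{nonzero}) for the complex conjugation $g\tau g^{-1}$. Since $T$ is torsion free, its kernel is closed and nowhere dense. So the $\phi$ satisfying (\ref{generic}) are dense. Choose $\phi_1,\dots,\phi_m$ among them as in Proposition \ref{divide}.

Let $C$ bound the valuations of the elements (\ref{generic}) for these $\phi_i$. Let $C'$ be a constant given by Theorem \ref{span} for $C$ and $m[F:\Q]$, valid for all $\chi\in\cX$. There are maps of lattices
$$\cL\xrightarrow{\ \alpha\ }\bigoplus_{\chi\in\cX}\Ind_K^\Q R(\chi)\xrightarrow{\ \beta\ }\cL$$
with $\beta\alpha=p^e$ for some $e$. Put $b=C'+e$, and take $N$ large enough for Theorem \ref{span} and so that $p^{N-b}\xi=0$.

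Now choose distinct large primes $\ell_i$ with Frobenius close to $\phi_i$. Each $\ell_i$ splits completely in $F$, because $F$ is totally real. The primes above it are inert in $K$ and $N$-admissible, and their Frobenius elements over $K$ are close to the $g\phi_i^2g^{-1}$. So they satisfy the hypotheses of Theorem \ref{span}.

Proposition \ref{divide} gives $x$ with $p^bx=p^{6c}\xi$, vanishing away from the $\ell_i$. By Shapiro's lemma $\alpha(x)$ is a tuple of classes $x_\chi\in H^1(K,W_\chi)$. They are killed by $p^N$ and vanish away from the $\ell_i$. Hence each $p^{C'}x_\chi$ is split by $K^\ab$. The restriction of $\alpha(x)$ to $\Omega$ has as its components the Galois conjugates of the $x_\chi$. Since $\Omega/\Q$ is Galois, $p^{C'}\alpha(x)$ is split by $\Omega$. So is its image $p^bx$ under $\beta$.
\end{proof}

\subsection{An auxiliary field of odd degree}\label{auxiliary}

In this subsection $k$ is a totally real Galois extension of $\Q$, of any finite degree.

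\begin{Lem}\label{field}
Let $a\ge1$, and let $k'$ be a number field. There are a prime $q$ which splits completely in $k'$, and a totally real field $F$ of degree a power of $p$, such that
\begin{enumerate}
\item $F$ is contained in an abelian extension of $k$, and is ramified only at $q$ and at primes ramified in $k$;
\item $F$ has a prime $\gP$ with $F_\gP=\Q_p$;
\item for every $R$, the $R[G_\Q]$-module $\Ind_k^\Q(R/p^a)$ is a subquotient of $\Ind_F^\Q(R/p^a)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\Sigma$ be a finite set of places of $k$ containing those above $p$ and $\infty$ and generating the class group. Choose $q$ prime to $\Sigma$ and split completely in $k'$ and in the field obtained from $k$ by adjoining all $p^a$-th roots of all $\Sigma$-units. Fix a prime $\gq$ of $k$ above $q$.

Let $J_\Sigma$ be the group of id\`eles which are units outside $\Sigma$. The id\`ele class group of $k$ is $J_\Sigma/\cO_{k,\Sigma}^\times$. A surjection
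$$J_\Sigma\longrightarrow(\cO_k/\gq)^\times\longrightarrow\Z/p^a\Z$$
exists and kills the $\Sigma$-units. It defines a character $\theta:G_k\to\Z/p^a\Z$ which is totally ramified at $\gq$, unramified elsewhere, and trivial at the places above $p$.

Put $I=\Ind_k^\Q(\Z/p^a\Z)$, and let $\Theta$ be a cocycle on $G_\Q$ with values in $I$ which corresponds to $\theta$ under Shapiro's lemma. Let $Y$ be the set $I$ with the affine action $u\mapsto gu+\Theta(g)$. The group $G_k$ acts on $Y$ by translations, through the tuple of conjugates of $\theta$. These conjugates are totally ramified at distinct primes, so all translations occur. Thus $Y$ is a transitive $G_\Q$-set, and is the set of embeddings of a field $F$ of degree $|I|$ satisfying (a).

Every complex conjugation lies in $G_k$ and acts by a translation of order at most two. As $p$ is odd it acts trivially, so $F$ is totally real. The class of $\Theta$ vanishes at $p$. Hence a decomposition group at $p$ has a fixed point on $Y$, which proves (b).

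Finally, $\Ind_F^\Q(R/p^a)$ is the module of all functions $Y\to R/p^a$. The affine functions form a submodule, and their quotient by the constants is $\Hom(I,R/p^a)\cong\Ind_k^\Q(R/p^a)$.
\end{proof}

\begin{Lem}\label{subquotient}
Let $F$ be as in Lemma \ref{field}, and put $K=FK_0$. For $R$ large enough there are a finite set $\cX$ of good characters and $G_\Q$-stable lattices $\cL\subset\cL'$ in $\bigoplus_{\chi\in\cX}\Ind_K^\Q\Phi(\chi)$ such that
$$\cL'/\cL\cong\Ind_k^\Q(R/p^a).$$
\end{Lem}
\begin{proof}
Let $\gamma$ be a topological generator of $\Gal(K_\infty/K)$. The product of $1-\chi(\gamma)$ over a $\Gal(\bar M_\gp/M_\gp)$-orbit of characters lies in $\gp\cO_\gp$. By Theorem \ref{input} there are infinitely many orbits of good characters. So we can choose $\cX$ such that
$$h(X)=\prod_{\chi\in\cX}(X-\chi(\gamma))$$
satisfies $p^a\mid h(1)$. Let $\gamma$ act on $R[X]/(h)$ as multiplication by $X$. This is a lattice in $\bigoplus\Phi(\chi)$, and it surjects onto the trivial module $R/p^a$. Inducing gives a surjection onto $\Ind_K^\Q(R/p^a)$, which contains $\Ind_F^\Q(R/p^a)$. Take for $\cL$ and $\cL'$ the preimages of the two submodules given by Lemma \ref{field}(c).
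\end{proof}

\begin{Thm}\label{exponent}
For every totally real Galois number field $k$, the image of
$$H^1(k,A)[\gp^\infty]\longrightarrow H^1(k^\solv,A)$$
is killed by $p^{6c}$.
\end{Thm}
\begin{proof}
Lift a given class to $\eta\in H^1(k,T_\gp(A)/p^a)$ for some $a\ge1$. We may replace $k$ by any totally real extension which is solvable over $k$ and Galois over $\Q$. Let $d_0$ be the discriminant of $K_0$.

Finitely many finite Galois extensions of completions of $k$ can be realized by a single solvable Galois extension in which the real places split \cite[Lemma 4.1.2]{cht}. Its Galois closure over $\Q$ is again totally real and solvable over $k$. We may therefore assume that $\eta$ is unramified everywhere and vanishes at the places dividing $pN_fd_0$. Next replace $k$ by a high layer of its cyclotomic $\Z_p$-extension. This kills any given finite set of unramified local classes away from $p$, and introduces no ramified primes other than $p$. So we may also assume that $\eta$ vanishes at all places dividing the discriminant $d_k$ of $k$.

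Apply Lemma \ref{field}, with $k'\supset k$ a Galois number field over which $\eta$ vanishes. Then $\eta$ also vanishes at the places above $q$. Take $R$, $\cX$, $\cL$ and $\cL'$ from Lemma \ref{subquotient}. By Shapiro's lemma $\eta$ gives a class in $H^1(\Q,T\otimes(\cL'/\cL))$. Let $\xi$ be its image under the map induced by
$$T\otimes(\cL'/\cL)\subset T\otimes(\cL\otimes\Phi/R)=W\otimes\cL.$$
The class $\xi$ vanishes at the primes dividing $pN_fd_0d_kq$, because $\eta$ does. At any other prime both $W\otimes\cL$ and $\xi$ are unramified, and the unramified cohomology is zero as before. It vanishes at infinity since $p$ is odd. So $\xi$ is locally trivial.

The field $\Omega=k^\solv$ is Galois over $\Q$. It contains $K$, and hence $K^\ab$. By Theorem \ref{lattice}, $p^{6c}\xi$ is split by $\Omega$.

It remains to recover $\eta$ from $\xi$. Shapiro's isomorphism is restriction to $k$ followed by the map on coefficients induced by evaluation at the identity,
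$$\cL'/\cL\cong\Ind_k^\Q(R/p^a)\longrightarrow R/p^a\subset\Phi/R.$$
Since $\Phi/R$ is injective, this extends to an $R$-linear map $\cL\otimes\Phi/R\to\Phi/R$. The extension is induced by a linear form $\cL\to R$. Over $\Omega$ this is a map of lattices, and it carries $\xi$ to the image of $\eta$ in $H^1(\Omega,W)$. So $p^{6c}\eta$ dies in
$$H^1(\Omega,\cA)=H^1(\Omega,A)[\gp^\infty]\otimes_{\cO_\gp}R.$$
As $R$ is free over $\cO_\gp$, the theorem follows.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix an odd prime $p$. We claim that a single positive integer kills the image of
\begin{equation}\label{restriction}
H^1(k_1,B)[p^\infty]\longrightarrow H^1(k_1^\solv,B)
\end{equation}
for all totally real or CM Galois number fields $k_1\supset k$.

Multiplication by some positive integer on $B$ factors through a product of abelian varieties $A/\Q$ attached to newforms with trivial character. We may take each to have an action of the maximal order of its Hecke field. It is enough to prove the claim for these. If the newform has complex multiplication, the torsion fields of $A$ are solvable. Every class in $H^1(k_1,A[p^a])$ then dies in a solvable extension.

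Otherwise, write $k_1(i)=k_2(i)$, with $k_2$ the maximal totally real subfield. It is Galois over $\Q$, and $k_2^\solv=k_1^\solv$. Let $A'$ be the quadratic twist of $A$ by $-1$, which is again attached to a newform with trivial character. As $p$ is odd,
$$H^1(k_2(i),A)[p^\infty]=H^1(k_2,A)[p^\infty]\oplus H^1(k_2,A')[p^\infty].$$
Theorem \ref{exponent}, applied to $A$ and $A'$ at every prime above $p$, proves the claim.

The cyclotomic $\Z_p$-extension $k_\infty$ of $k$ has $p$-cohomological dimension at most one \cite[II.3.3]{serre}. Hence $H^1(k_\infty,B[p^\infty])$ is divisible, and so is its quotient $H^1(k_\infty,B)[p^\infty]$. A class in $H^1(k,B)[p^\infty]$ therefore becomes divisible by the integer of the claim in some finite layer $k_1$. It dies under (\ref{restriction}), and $k_1^\solv=k^\solv$. Every class of odd order is a sum of such classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
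Let $X$ be the curve. By modularity \cite{bcdt} and Theorem \ref{thmB}, its class in $H^1(k^\solv,E)$ has order a power of $2$. So it suffices to show that this group has no element of order two.

Suppose the torsor $X'$ over $k^\solv$ has class killed by $2$. Then $\mathrm{Pic}^2(X')$ has a rational point, and this divisor class defines a map of degree two from $X'$ to a conic. Since $k^\solv$ has no quadratic extensions, the conic has a rational point, and so does the fibre above that point.
\end{proof}

\end{document}
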